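\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.8cm]{geometry}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\pf}{\noindent{\bf Proof.} }

\title{Smoothness of non-orientable line defects\\ in liquid crystals with variable degree of orientation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A nematic line field $Q=s(n\otimes n-\frac13 Id)$ of finite energy can fail to be orientable in a simply-connected domain only if $s$ is allowed to vary. In Ericksen's model, with elastic energy $k|\nabla s|^2+s^2|\nabla n|^2$, the defects of a minimizer are the zeros of $s$. For $k>1$ they were known to form isolated points and H\"older continuous curves of finite length.

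We prove that these curves are $C^\infty$ away from a locally finite set of points. Along them the minimizer has a unique half-strength profile, whose amplitude and orientation vary smoothly.

The local theorem behind this result holds for all $k\ge\frac13$. It therefore includes the half-strength lines of the one-constant Landau--de Gennes energy restricted to uniaxial tensors.
\end{abstract}

\section{Introduction}

The continuum theories of nematic liquid crystals differ most in what they say about defects. The Oseen--Frank theory uses a unit vector field $n$. The constrained Landau--de Gennes theory uses the line field determined by $n$, and so respects the head-to-tail symmetry of the molecules. Ball and Zarnescu \cite{BZ} compared the two, and showed that on a simply-connected domain every line field in $W^{1,2}$ can be oriented. The defects in which the symmetry is most visible are the lines of strength $\frac12$, around which $n$ turns into $-n$. Neither theory can describe them, because their energy is infinite \cite{Ball}. This paper concerns the simplest theory in which such lines are singularities of finite energy, and determines their regularity.

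The de Gennes tensor $Q$ is the traceless part of the second moment of the distribution of molecular orientations. We consider uniaxial tensors
\[
Q=s\Big(n\otimes n-\frac13 Id\Big),\qquad s\ge0,\quad n\in\mathbb S^2 .
\]
In \cite{BZ} the scalar order parameter $s$ is a constant. Following Ericksen \cite{E} we let it vary, and minimize
\begin{equation}\label{energy}
\mathcal F[Q]=\int_\Omega\big[k|\nabla s|^2+s^2|\nabla n|^2+\psi(s)\big]\,dx,\qquad\Omega\subset\R^3 .
\end{equation}
Here $k$ is a material constant and $\psi$ is a bulk potential. The elastic density equals $\frac12|\nabla Q|^2+(k-\frac13)|\nabla s|^2$. Thus it makes sense without an orientation, and for $k=\frac13$ it is the one-constant Landau--de Gennes density. The \emph{defect set} is $\cZ=\{s=0\}$.

The regularity theory for (\ref{energy}) begins with Lin \cite{L}. Hardt and Lin \cite{HL} showed that for $k>1$ the defects of \emph{oriented} minimizers are isolated points. They introduced the line-field version of the model, in which $\cZ$ has dimension at most one. For this version and $k>1$, Alper, Hardt and Lin \cite{AHL} proved that $\cZ$ is locally a finite union of isolated points and H\"older continuous curves with finitely many crossings. Alper \cite{A} proved that the curves have finite length. To our knowledge it has remained open whether they are even $C^1$. The case $k=1$, $\psi=0$ is special, since the equations are then linear and minimizers are two-valued harmonic functions. Their branch sets near points of lowest frequency are $C^{1,\gamma}$ by Krummel and Wickramasekera \cite{KW}, and analytic by Krummel \cite{K}. In the unconstrained Landau--de Gennes theory with the usual polynomial potential minimizers are smooth, and line defects appear only in a singular limit \cite{C}.

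We show that for every $k>1$ the defect set of a minimizer is an embedded $C^\infty$ curve outside a locally finite set (Theorem~\ref{global}). At each exceptional point an even number of smooth arcs, possibly zero, come together. Along the curve the defect has strength $\frac12$ and $s$ vanishes like the distance to the power $1/(2\sqrt k)$. The amplitude of $s$ and the plane in which the director turns depend smoothly on the point. In a simply-connected domain this curve is the only obstruction to orientability. The result follows from a local theorem, valid for all $k\ge\frac13$: a minimizer that is close in $L^2$ to a straight half-strength line has exactly one defect line, and this line is smooth (Theorem~\ref{local}).

The scheme of $L^2$ estimates and blow-up that we use is due to Simon \cite{S}, and was adapted to two-valued functions in \cite{KW}. The use of a hodograph transformation goes back to Kinderlehrer and Nirenberg \cite{KN}, and appears for branch sets in \cite{K}. For $k\ne1$ the order parameter space is curved, with curvature that is unbounded at the isotropic state. The director can also tilt out of its plane, differently at each point of the line, and so the hodograph transformation is in general only Lipschitz. We overcome this by working with the energy in the hodograph variables. Its quadratic part is coercive in a weighted $L^2$ space, and this suffices to gain derivatives along the line.

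Section 2 describes the order parameter space and recalls the basic properties of minimizers. Section 3 classifies straight defect lines. Section 4 contains the local theorem, and Section 5 applies it to the whole defect set.

\section{Preliminaries and notation}

We fix $k\ge\frac13$ and put
\[
\alpha=\frac1{2\sqrt k}\in(0,1).
\]
We assume that $\psi\in C^1([0,\infty))$ and $|\psi'(s)|\le Cs$. The growth at infinity is no real restriction. If $\psi$ is increasing beyond a value $s_1$ that bounds the Dirichlet data, truncation gives $s\le s_1$, and $\psi$ may be modified above $s_1$. This covers the usual quartic and singular potentials.

The map $Q\mapsto u=(\sqrt{k-1/3}\,s,\,Q/\sqrt2)$ identifies the admissible tensors with a cone $\cC\subset\R^6$ over $\R P^2$, smooth away from its vertex $0$. We write $t=|u|=\sqrt k\,s$. The elastic density becomes
\[
|\nabla u|^2=|\nabla t|^2+4\alpha^2t^2|\nabla n|^2 .
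\]
There is a Lipschitz retraction $\Pi:\R^6\to\cC$. To obtain it, multiply the nearest point projection, defined in a conical neighbourhood of $\cC$, by a zero-homogeneous cut-off function.

\begin{definition}
We write $u\in\cM(\Lambda)$ if $u\in W^{1,2}_{loc}(\Omega,\cC)$ minimizes $\int|\nabla u|^2+G(|u|)$ under compactly supported changes, for some $G\in C^1$ with $G(0)=0$ and $|G'(t)|\le\Lambda t$.
\end{definition}

Local minimizers of (\ref{energy}) belong to $\cM(\Lambda)$ for some $\Lambda$. If $u\in\cM(\Lambda)$, then $\lambda u(y+r\,\cdot)\in\cM(\Lambda r^2)$ for all $\lambda>0$. The class is also invariant under rotations of $x$ and, independently, of $n$. The variations $(1+\epsilon\chi)u$ and $u(x+\epsilon Y(x))$ give
\begin{gather}
\Delta|u|^2=2|\nabla u|^2+|u|G'(|u|),\label{outer}\\
\int T_{ij}\,\partial_jY_i+G(|u|)\,{\rm div}\,Y=0,\qquad T_{ij}=|\nabla u|^2\delta_{ij}-2\,\partial_iu\cdot\partial_ju .\label{inner}
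\end{gather}

Where $t>0$ and $n\ne\pm e_3$ we write
\[
n=(\cos\varphi\cos\tfrac\vartheta2,\ \cos\varphi\sin\tfrac\vartheta2,\ \sin\varphi),\qquad w=t^{1/\alpha}e^{i\vartheta},\qquad h=te^{i\alpha\vartheta}.
\]
The pairs $(\vartheta,\varphi)$ and $(\vartheta+2\pi,-\varphi)$ give the same line. Thus $w$ is single-valued, while $h=w^\alpha$ and $\varphi$ are multi-valued. In these coordinates
\begin{equation}\label{metric}
|\nabla u|^2=|\nabla h|^2+\alpha^2t^2\big(4|\nabla\varphi|^2-\sin^2\!\varphi\,|\nabla\vartheta|^2\big),\qquad|\nabla h|^2=\alpha^2|w|^{2\alpha-2}|\nabla w|^2 .
\end{equation}

Points of $\R^3$ are written $x=(\zeta,z)$, with $\zeta=x_1+ix_2=\rho e^{i\theta}$, and $r=|x|$. The \emph{straight half-strength line} $u_0=u_0(\zeta)$ is defined by $w=\zeta$, $\varphi=0$, that is
\[
t=\rho^\alpha,\qquad n=(\cos\tfrac\theta2,\sin\tfrac\theta2,0).
\]
A \emph{model} is a map obtained from $u_0$ by a rigid motion of $x$, a rotation of $n$, and multiplication by a positive number. Its zero set is its \emph{axis}. Constants depend only on $k$ unless stated otherwise.

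The next two propositions are essentially contained in \cite{L,HL,AHL}. We include proofs because we need uniformity in the class $\cM(\Lambda)$.

\begin{proposition}\label{basic}
Let $\Lambda\le1$.

$($i$)$ There is $\gamma_0>0$ such that every $u\in\cM(\Lambda)$ in $B_2$ satisfies $\|u\|_{C^{\gamma_0}(B_1)}+\|\nabla u\|_{L^2(B_1)}\le C\|u\|_{L^2(B_2)}$.

$($ii$)$ If $u_j\in\cM(\Lambda_j)$ is bounded in $L^2_{loc}$ and $\Lambda_j\to0$, a subsequence converges locally uniformly and in $W^{1,2}_{loc}$ to a map in $\cM(0)$.

$($iii$)$ Let $\gamma<1$, and let $B$ be a ball whose closed double $2B$ misses the $z$-axis. If $u\in\cM(\Lambda)$ in $2B$ and $\epsilon=\|u-u_0\|_{L^2(2B)}+\Lambda$ is small enough, then $\|u-u_0\|_{C^{1,\gamma}(B)}\le C(B,\gamma)\,\epsilon$.
\end{proposition}

\pf Two $\cC$-valued maps can be joined across a thin shell by interpolating linearly and applying $\Pi$. The usual comparison argument then shows that a $W^{1,2}$-bounded sequence of maps that minimize the Dirichlet integral up to errors tending to zero subconverges in $W^{1,2}_{loc}$ to a minimizer. So (ii) follows from (i).

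The bounds in $L^\infty$ and $W^{1,2}$ follow from (\ref{outer}), and we normalize so that $|u|\le1$ on $B_{3/2}$. On each ball of radius $R$ in $B_{3/2}$ the map $u$ then minimizes the Dirichlet integral up to an error $CR^3$. Put $e(R)=R^{-1}\int_{B_R(y)}|\nabla u|^2$. Comparison with the zero-homogeneous extension shows that $e(R)+CR^2$ is nondecreasing. We claim that, for some fixed $\tau\in(0,1)$,
\[
e(\tau R)\le\tfrac12e(R)+R^2/\tau .
\]
By Morrey's lemma this gives (i).

If the claim fails along a sequence $\tau_j\to0$, then $R_j^2/e_j(R_j)\to0$. After rescaling we have maps $u_j$ on $B_1$, of energy $1$, that minimize up to errors tending to zero. Choose $p_j\in\cC$ with $u_j-p_j$ bounded in $L^2$. If $p_j$ is bounded, $u_j$ subconverges to some $v\in\cM(0)$. If $|p_j|\to\infty$, the sets $\cC-p_j$ subconverge smoothly to a $3$-plane. The same comparison argument then shows that $u_j-p_j$ subconverges in $W^{1,2}_{loc}$ to a harmonic function $v$. In both cases monotonicity gives $R^{-1}\int_{B_R}|\nabla v|^2\ge\frac12$ for all $R<1$. This is impossible: $\Delta|v|^2=2|\nabla v|^2$, so the spherical means of $|v|^2$ would tend to $-\infty$ as $R\to0$.

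In (iii), $u$ is uniformly close to $u_0$ by (i). It is thus a H\"older continuous minimizer with values in the smooth part of $\cC$, and the standard theory of such maps bounds it in $C^1$ on $\frac32B$. Subtracting the equations for $u$ and $u_0$, we find that $d=u-u_0$ satisfies $|\Delta d|\le C(|d|+|\nabla d|+\Lambda)$. The interior $W^{2,p}$ estimates give the result. $\Box$

\medskip
For spheres with a given centre $y$ we define Almgren's frequency $N$ by
\[
H(r)=r^{-2}\int_{\partial B_r}|u|^2,\qquad D(r)=r^{-1}\int_{\partial B_r}u\cdot u_r=\tfrac12rH'(r),\qquad N(r)=\frac{D(r)}{H(r)} .
\]

\begin{proposition}\label{freq}
Let $u\in\cM(\Lambda)$ in a domain, $u\not\equiv0$. For $\Lambda r^2\le1$ we have $H(r)>0$, the function $N(r)+C\Lambda r^2$ is nondecreasing, and
\begin{equation}\label{weiss}
\frac d{dr}\Big[r^{-2\alpha}(D-\alpha H)\Big]=2r^{-3-2\alpha}\int_{\partial B_r}|ru_r-\alpha u|^2+O(\Lambda r^{1-2\alpha}H).
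\end{equation}
The limit $N_y=N(0+)$ is upper semicontinuous in $y$. As $r\to0$, the maps $H(r)^{-1/2}u(y+r\,\cdot)$ subconverge to nonzero maps in $\cM(0)$ that are homogeneous of degree $N_y$.
\end{proposition}

\pf By (\ref{outer}), $\int_{B_r}|u|^2\le r^3H(r)$ and $rD=\int_{B_r}(|\nabla u|^2+\frac12|u|G')$. Using radial fields in (\ref{inner}) we obtain
\[
D'=\frac2r\int_{\partial B_r}|u_r|^2+O(\Lambda rH).
\]
This gives (\ref{weiss}), and also $N'\ge-C\Lambda r$ by the Cauchy--Schwarz inequality. Integrating $rH'=2NH$ gives a doubling inequality. Hence $u$ cannot vanish on an open set, $H>0$, and Proposition~\ref{basic}(ii) applies to the rescaled maps. A limit has constant frequency, and is homogeneous by the case of equality in the Cauchy--Schwarz inequality. Semicontinuity follows from monotonicity. $\Box$

\medskip
These limits are the \emph{tangent maps} at $y$. If $u(y)=0$ then $N_y>0$, by uniform convergence. Suppose that $u_*\in\cM(0)$ is homogeneous of degree $\beta$ and vanishes at $y\ne0$. Then
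\begin{equation}\label{reduce}
\text{every tangent map of $u_*$ at $y$ is constant in the direction $y$, and has degree at most $\beta$.}
\end{equation}
The first assertion follows by rescaling $x\cdot\nabla u_*=\beta u_*$. The second holds because the frequency centred at $y$ tends to $\beta$ as $r\to\infty$.

\section{Straight defect lines}

For $k>1$ the following classification goes back to \cite{HL,AHL}.

\begin{proposition}\label{straight}
Let $v\in\cM(0)$ in $\R^3$ be nonzero, independent of $z$, and homogeneous of degree $\beta>0$. Then $\beta=m\alpha$ for an integer $m\ge1$. If $m=1$, then $v$ is a model. If $k>1$, then $m=1$.
\end{proposition}

\pf The map $v$ is also a minimizer in the $\zeta$-plane. In a sector where $v\neq0$ the equation for $n$ says that $t^2n\wedge n_\theta$ is independent of $\theta$. So $n$ moves on a great circle, which we take to be $\varphi=0$. By (\ref{metric}), $h$ is harmonic, and hence
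\[
h=c_1\zeta^\beta+c_2\bar\zeta^\beta .
\]

Suppose that $v$ vanishes on a ray. Then each maximal sector on which $v\ne0$ has $|c_1|=|c_2|$, constant $n$, and opening $\pi/\beta$. These sectors fill the plane, since $v$ does not vanish on an open set. A tangent map at a point of the ray is therefore a minimizing path which enters the vertex along one ray of $\cC$ and leaves along another. But two rays of $\cC$ make an angle at most $\alpha\pi<\pi$, so this path can be shortened.

Thus $v\ne0$ for $\zeta\ne0$, and we may assume $|c_1|>|c_2|$. Since $|h|$ is single-valued, either $c_2=0$ or $2\beta$ is an integer. In both cases $\arg h$ increases by $2\pi\beta$ in one turn, while $\vartheta$ increases by $2\pi m$ for some integer $m$. Hence $\beta=m\alpha$. If $m=1$ and $c_2\ne0$, then $\beta=\frac12$ and $h_\zeta\overline{h_{\bar\zeta}}=c_1\bar c_2/(4\zeta)$. This is impossible, because by (\ref{inner}) this function is holomorphic across the origin. So $v$ is a model when $m=1$.

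Now let $k>1$, so that $\alpha<\frac12$. We vary $\varphi$ and put $g=t\varphi$. Since $\Delta t=\alpha^2t|\nabla\vartheta|^2$, the second variation is a positive multiple of $\int|\nabla g|^2-(\frac14-\alpha^2)|\nabla\vartheta|^2g^2$. A logarithmic cut-off in $\rho$ gives
\[
\int_0^{2\pi}g_\theta^2\,d\theta\ge\Big(\frac14-\alpha^2\Big)\int_0^{2\pi}\vartheta_\theta^2\,g^2\,d\theta\qquad\text{whenever }g(\theta+2\pi)=(-1)^mg(\theta).
\]
For even $m$ this fails with $g=1$. For odd $m$ we add the inequalities for $\cos\frac\theta2$ and $\sin\frac\theta2$, and obtain $m^2-(2\beta)^2\le1$. If $c_2\ne0$, then $2\beta$ is an integer less than $m$, and so $m=1$.

It remains to exclude $v=u_0(\zeta^m)$ with $m\ge3$. The energy of a planar map $u_0\circ f$ is
\[
\alpha^2\int|f|^{2\alpha-2}\big(4|f_{\bar\zeta}|^2+2\det\nabla f\big),
\]
and the second term depends only on the boundary values of $f$. The polynomial $p=\zeta^m-m\zeta+m-1$ has a double zero at $1$. The blow-up of $u_0\circ p$ there has $m=2$ and is not minimizing. So a compactly supported change lowers the energy of $u_0\circ p$ by some $c>0$. Interpolate between $p$ and $\zeta^m$ in $R/2<|\zeta|<R$. The resulting map agrees with $v$ on $|\zeta|=R$, and its energy exceeds that of $v$ by $O(R^{2-2m(1-\alpha)})$. This is less than $c$ for large $R$, contradicting the minimality of $v$. $\Box$

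\begin{corollary}\label{lower}
If $y$ is a non-isolated zero of $u\in\cM(\Lambda)$, $u\not\equiv0$, then $N_y\ge\alpha$.
\end{corollary}

\pf Rescale by the distances from $y$ to other zeros. This gives a tangent map vanishing at a point of the unit sphere. Now apply (\ref{reduce}) and Proposition~\ref{straight}. $\Box$

\section{Regularity near a half-strength line}

\begin{theorem}\label{local}
For each $k\ge\frac13$ there are $\gamma\in(0,1)$, $\delta_0>0$ and $C$ with the following property. Let $u\in\cM(\Lambda)$ in $B_1$, and suppose that
\begin{equation}\label{delta}
\delta^2:=\int_{B_1}|u-u_0|^2+\Lambda\le\delta_0^2 .
\end{equation}
Then the zeros of $u$ in $\{\rho<\frac14,\ |z|<\frac14\}$ form the graph $\zeta=a(z)$ of a $C^\infty$ function with $|a|+|a'|\le C\delta$. For each point $Z$ of the graph there is a model $u^Z$, with axis through $Z$ and depending smoothly on $Z$, such that
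\begin{equation}\label{rate}
R^{-3-2\alpha}\int_{B_R(Z)}|u-u^Z|^2\le C\delta^2R^{2\gamma},\qquad0<R\le\tfrac14 .
\end{equation}
\end{theorem}

The proof occupies the three subsections below. We assume (\ref{delta}) throughout, with $\delta_0$ small, and write $d=u-u_0$.

\subsection{Estimates at the zeros}

\begin{lemma}\label{key}
We have $\int_{B_{3/4}}\rho^2|\nabla d|^2\le C\delta^2$. If $0$ is a non-isolated zero of $u$, then also
\begin{equation}\label{keyest}
\int_{B_{1/2}}|u_z|^2+\frac{|x\cdot\nabla u-\alpha u|^2}{r^{3+2\alpha}}\le C\delta^2 .
\end{equation}
\end{lemma}

\pf Cover $B_{3/4}$, less the axis, by balls $B$ of radius $\rho_B/40$ whose doubles have bounded overlap. Here $\rho_B$ is the distance from the centre of $B$ to the axis. If the mean of $|d|^2$ on $2B$ is less than a small fixed multiple of $\rho_B^{2\alpha}$, then Proposition~\ref{basic}(iii), rescaled, gives
\[
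\rho_B^2\int_B|\nabla d|^2\le C\int_{2B}|d|^2+C\Lambda^2|B| .
\]
Otherwise $\int_{2B}(|u|^2+|u_0|^2)\le C\int_{2B}|d|^2$, and the same inequality follows from Proposition~\ref{basic}(i). Summing proves the first assertion.

Let $\eta(r)$ be nonincreasing, equal to $1$ for $r\le\frac12$ and to $0$ for $r\ge\frac34$, with $|\eta'|^2\le C\eta$. Put
\[
P=\rho u_\rho-\alpha u=\rho d_\rho-\alpha d,\qquad q=|u_\theta|^2-\alpha^2|u|^2 .
\]
Taking $Y=\eta(r)(x_1,x_2,0)$ in (\ref{inner}) gives
\[
\int2\eta|u_z|^2+\frac{\eta'}r\Big[\rho^2|\nabla u|^2-2(x\cdot\nabla u)\cdot(\rho u_\rho)\Big]=O(\Lambda).
\]
Substituting $\rho u_\rho=\alpha u+P$ and $x\cdot\nabla u=\alpha u+P+zu_z$, we can write this as
\begin{equation}\label{ident}
2\int\eta|u_z|^2+2\alpha\int\frac{|\eta'|}r\,u\cdot(x\cdot\nabla u-\alpha u)
=\int\frac{|\eta'|}r\Big[q-|P|^2+\rho^2|u_z|^2-2z\,u_z\cdot P\Big]+O(\Lambda).
\end{equation}
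Since $|u_{0,\theta}|=\alpha|u_0|$, on almost every circle about the axis we have
\[
\int q\,d\theta=\int\big[|d_\theta|^2-\alpha^2|d|^2-2d\cdot\nu\big]\,d\theta,\qquad\nu=u_{0,\theta\theta}+\alpha^2u_0=\rho^2\Delta u_0 .
\]
The vector $\nu$ is normal to $\cC$ at $u_0$, and $|\nu|\le C\rho^\alpha$. Therefore $|d\cdot\nu|\le C|d|^2$. This follows from the smoothness and homogeneity of $\cC$ when $|d|\le c\rho^\alpha$, and is trivial otherwise. By the first assertion, the right side of (\ref{ident}) is now at most $\int\eta|u_z|^2+C\delta^2$.

The second integral on the left of (\ref{ident}) equals $\int|\eta'|\,r\,(D-\alpha H)\,dr$. By Corollary~\ref{lower} we have $N(r)\ge\alpha-C\Lambda r^2$. Hence $H(r)\le Cr^{2\alpha}$ and $\liminf_{r\to0}r^{-2\alpha}(D-\alpha H)\ge0$. Integrating (\ref{weiss}) gives, for $\frac12\le r\le\frac34$,
\[
r^{-2\alpha}(D-\alpha H)\ge2\int_{B_{1/2}}\frac{|x\cdot\nabla u-\alpha u|^2}{|x|^{3+2\alpha}}-C\Lambda ,
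\]
and (\ref{keyest}) follows. $\Box$

\begin{lemma}\label{zeros}
For each $|z|\le\frac12$ there is a non-isolated zero $Z=(a,z)$ of $u$ with $|a|<\frac14$. Every such zero satisfies $|a|\le C\delta$ and
\begin{equation}\label{loggrowth}
\int_{B_\tau(Z)}|u-u_0(\cdot-Z)|^2\le C\delta^2\tau^{3+2\alpha}|\log\tau|,\qquad0<\tau\le\tfrac1{16}.
\end{equation}
Moreover $\int_{B_{1/2}}|u_z|^2\le C\delta^2$, and
\begin{equation}\label{noncon}
\int_{B_{1/2}\cap\{\rho<\tau\}}|d|^2\le C\delta^2\tau^{2\alpha}\qquad\text{for }C\delta\le\tau\le\tfrac1{64}.
\end{equation}
\end{lemma}

\pf For small $\delta_0$ the map $u$ is uniformly close to $u_0$ on $B_{9/10}$. So its zeros there lie close to the axis, and its restriction to each circle $\{\rho=\frac14,\ z={\rm const}\}$, $|z|\le\frac12$, is not contractible in $\cC\setminus\{0\}$. The disc bounded by this circle therefore contains a zero. The isolated zeros are countable and the others form a closed set, so each disc contains a non-isolated zero $Z=(a,z)$.

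Since $u_0\in W^{1,2}_{loc}$, we have $\int_{B_{1/4}(Z)}|u-u_0(\cdot-Z)|^2\le C(\delta^2+|a|^2)$. We apply Lemma~\ref{key} in $B_{1/4}(Z)$. For $f(R,\omega)=R^{-\alpha}\big(u(Z+R\omega)-u_0(R\omega)\big)$ it gives
\[
\int_0^{1/8}\|Rf_R\|^2_{L^2(\mathbb S^2)}\,\frac{dR}R\le C(\delta^2+|a|^2).
\]
Hence $\|f(R,\cdot)\|_{L^2}^2\le C(\delta^2+|a|^2)|\log R|$. This is (\ref{loggrowth}), with $\delta^2+|a|^2$ in place of $\delta^2$.

For $|a|\le\tau$, scaling shows that $\int_{B_\tau(Z)}|u_0-u_0(\cdot-Z)|^2$ lies between two positive multiples of $|a|^2\tau^{1+2\alpha}$. Thus
\[
c|a|^2\tau^{1+2\alpha}\le2\delta^2+C(\delta^2+|a|^2)\tau^{3+2\alpha}|\log\tau| .
\]
Fixing $\tau$ small, and then $\delta_0$, we get $|a|\le C\delta$. It follows that $\int_{B_\tau(Z)}|d|^2\le C\delta^2\tau^{1+2\alpha}$ for $\tau\ge|a|$. Covering the tube by $O(1/\tau)$ such balls of radius $4\tau$ gives (\ref{noncon}). The bound on $u_z$ follows from (\ref{keyest}) in the balls $B_{1/8}(Z)$, and from the first part of Lemma~\ref{key} away from the axis. $\Box$

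\subsection{Improvement of the approximation}

We put $\gamma_*=\min\{1,\ 2-2\alpha,\ \sqrt{2+\alpha^2}-\alpha\}>0$ and $\gamma=\gamma_*/2$.

\begin{lemma}\label{decay}
There is $\kappa\in(0,\frac14)$, with $\kappa^2\le\frac14\kappa^{2\gamma}$, such that the following holds for small $\delta_0$. If $0$ is a non-isolated zero of $u$, there is a model $u_1$ with
\[
\kappa^{-3-2\alpha}\int_{B_\kappa}|u-u_1|^2\le\tfrac14\kappa^{2\gamma}\delta^2 .
\]
It is obtained from $u_0$ by rotations of $x$ and $n$, and by a scalar factor, all within $C\delta$ of the identity.
\end{lemma}

\pf It suffices to prove the conclusion along a subsequence of any sequence of such maps with $\delta\to0$, with $\kappa$ and $C$ independent of the sequence. Note that $\Lambda\le\delta^2$. By Proposition~\ref{basic}(iii) a subsequence of $d/\delta$ converges in $C^1_{loc}$ off the axis to a field $v$ tangent to $\cC$ along $u_0$. By (\ref{noncon}) it also converges in $L^2(B_{1/2})$, and $\|v\|_{L^2(B_{1/2})}\le1$.

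\smallskip\noindent{\it Step 1. The linearized equations.} Let $f=\lim(h-\zeta^\alpha)/\delta$ and $g=\lim2\alpha t\varphi/\delta$. Then $|v|^2=|f|^2+g^2$, and (\ref{metric}) gives, off the axis,
\[
\Delta f=0,\qquad\Delta g+\Big(\frac14-\alpha^2\Big)\frac g{\rho^2}=0 .
\]
In one turn $f$ is multiplied by $e^{2\pi i\alpha}$ and $g$ by $-1$. So we can write
\[
f=\sum_{j\in\mathbb Z}f_j(\rho,z)e^{i(\alpha+j)\theta},\qquad g=\sum_{j\in\mathbb Z+1/2}g_j(\rho,z)e^{ij\theta}.
\]
To each coefficient we assign an exponent $\sigma$:
\[
\sigma=\alpha-1\ \text{ for }f_{-1},\qquad\sigma=|\alpha+j|\ \text{ for }f_j,\ j\ne-1,\qquad\sigma=\sqrt{j^2-\tfrac14+\alpha^2}\ \text{ for }g_j .
\]
Writing the coefficient as $\rho^\sigma F$, we have, for $\rho>0$,
\[
L_\sigma F:=F_{\rho\rho}+\frac{1+2\sigma}\rho F_\rho+F_{zz}=0 .
\]

\smallskip\noindent{\it Step 2. The conditions on the axis.} We claim that, for every coefficient,
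\begin{equation}\label{veryweak}
\iint F\,L_\sigma\chi\ \rho^{1+2\sigma}\,d\rho\,dz=0
\end{equation}
for all smooth functions $\chi$ of $(\rho^2,z)$ with compact support in $B_{1/2}$.

Divide (\ref{loggrowth}) by $\delta^2$ and pass to the limit. For each $|z_0|\le\frac12$ we obtain a horizontal vector $b=b(z_0)$, with $b(0)=0$, such that
\begin{equation}\label{limitgrowth}
\int_{B_\tau((0,z_0))}|v+b\cdot\nabla u_0|^2\le C\tau^{3+2\alpha}|\log\tau| .
\end{equation}
The field $b\cdot\nabla u_0$ contributes only to $f_{-1}$. Every other coefficient therefore has $L^2$ norm at most $C\tau^{1+\alpha}|\log\tau|^{1/2}$ on $B_{1/2}\cap\{\rho<\tau\}$, and has $\sigma>0$. Cutting off $\chi$ at distance $\tau$ from the axis produces an error $O(\tau^{\sigma+\alpha}|\log\tau|^{1/2})$. This proves (\ref{veryweak}) for these coefficients.

For $f_{-1}$ the claim expresses the absence of a force on the defect. Take $Y=\chi e_i$, $i=1,2$, in (\ref{inner}). The first two rows of $T$ vanish identically for $u_0$, and $|\partial_1\chi|+|\partial_2\chi|\le C\rho$. Hence
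\[
|T_{ij}\partial_j\chi|\le C\big(\rho|\nabla d|+|u_z|\big)\big(|\nabla u|+|\nabla u_0|\big).
\]
By Lemmas~\ref{key} and~\ref{zeros}, and since $u\to u_0$ in $W^{1,2}(B_{1/2})$, the tube $\{\rho<\tau\}$ contributes at most $C\delta(\tau^\alpha+o(1))$. Outside the tube, (\ref{metric}) gives
\[
\sum_j(T_{1j}+iT_{2j})\partial_j\chi=-2\,\overline{h_\zeta}\,\big(4h_{\bar\zeta}\chi_\zeta+h_z\chi_z\big)+O(\delta^2).
\]
We divide by $\delta$, pass to the limit, and then let $\tau\to0$. With $f=\zeta^{\alpha-1}\tilde f$ the result is
\[
\int\rho^{2\alpha-2}\big(4\tilde f_{\bar\zeta}\chi_\zeta+\tilde f_z\chi_z\big)\,dx=0 .
\]
The mean of $\tilde f$ in $\theta$ is $F=\rho^{1-\alpha}f_{-1}$, so $\iint(F_\rho\chi_\rho+F_z\chi_z)\rho^{2\alpha-1}\,d\rho\,dz=0$. Integrate by parts over $\rho>\tau$. The boundary term is $O(\tau^{2\alpha}\int|F(\tau,z)|\,dz)$. It tends to zero along a sequence, because $F\rho^{2\alpha-1}$ is integrable. This proves (\ref{veryweak}).

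\smallskip\noindent{\it Step 3. Expansion.} In all cases $\sigma>-1$. Let $P_l$ be the orthogonal polynomials for the weight $(1-\xi^2)^\sigma$ on $(-1,1)$. Then $r^lP_l(z/r)$ is a polynomial in $(\rho^2,z)$ annihilated by $L_\sigma$. Expand $F=\sum_lc_l(r)r^lP_l(z/r)$, and take $\chi=\eta(r)r^lP_l(z/r)$ in (\ref{veryweak}), with $\eta$ constant near $0$. This gives
\[
\int c_l\,\big(r^{2l+2+2\sigma}\eta'\big)'\,dr=0 .
\]
Since $\eta(0)$ is arbitrary, $c_l$ is constant. Thus $v$ is a sum of homogeneous fields of degrees $\sigma+l$, which are mutually orthogonal on every sphere about $0$.

The term of degree $\alpha-1$ vanishes, by (\ref{limitgrowth}) with $z_0=0$. The terms of degree $\alpha$ add up to a field $v_0$ of the form
\[
f=c_1z\,\zeta^{\alpha-1}+c_2\zeta^\alpha,\qquad g=\rho^\alpha\big(c_3\cos\tfrac\theta2+c_4\sin\tfrac\theta2\big),
\]
with $c_1,c_2\in\mathbb C$ and $c_3,c_4\in\R$, all bounded by $C$. Every other term has degree at least $\alpha+\gamma_*$. Therefore
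\[
\int_{B_\kappa}|v-v_0|^2\le(2\kappa)^{3+2\alpha+2\gamma_*}.
\]
The constant $c_1$ corresponds to tilting the axis, $c_2$ to changing the amplitude and rotating $n$ about $e_3$, and $c_3,c_4$ to the other rotations of $n$. Since $u_0\in W^{1,2}_{loc}$, there are models $u_1$ of the required kind with $(u_1-u_0)/\delta\to v_0$ in $L^2(B_1)$. As $\gamma<\gamma_*\le1$, the lemma follows for any sufficiently small fixed $\kappa$. $\Box$

\medskip
Let $Z=(a,z)$ be one of the zeros in Lemma~\ref{zeros}. We apply Lemma~\ref{decay} repeatedly at $Z$, starting in $B_{1/4}(Z)$. After each step we rescale, rotate and normalize so that the new model is $u_0$. Since $\Lambda$ is multiplied by $\kappa^2$, the quantity $\delta$ is reduced at least by the factor $\kappa^\gamma$. The models converge geometrically to a model $u^Z$ that satisfies (\ref{rate}). Its parameters are within $C\delta$ of those of $u_0(\cdot-Z)$.

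By (\ref{rate}) and Proposition~\ref{basic}(i), $R^{-\alpha}|u-u^Z|$ is uniformly small on $B_R(Z)$ for all $R\le\frac18$. So every other zero near $Z$ lies in a narrow double cone with vertex $Z$ about the vertical direction. All zeros lie close to the $z$-axis. It follows that the zeros in $\{\rho<\frac14,\ |z|\le\frac12\}$ form a Lipschitz graph $\Gamma=\{Z(z)=(a(z),z)\}$.

Finally, let $x$ lie in the horizontal plane through $Z$, with $R=|x-Z|\le\frac18$. Then (\ref{rate}) and Proposition~\ref{basic}(iii) give
\begin{equation}\label{whitney}
\big\|R^{-\alpha}(u-u^Z)(x+R\,\cdot)\big\|_{C^{1,\gamma}(B_{1/10})}\le C\delta R^\gamma .
\end{equation}

\subsection{Derivatives of all orders}

By (\ref{whitney}) the coordinates $w,\varphi$ of $u$ are defined off $\Gamma$ in $\{\rho<\frac1{10},\ |z|<\frac13\}$, and
\[
|\nabla(w-\zeta)|+|\varphi|+|w|\,|\nabla\varphi|\le C\delta .
\]
We put $w=0$ on $\Gamma$. Then $x\mapsto(w,z)$ is bi-Lipschitz, and its image contains $K=\{|w|<\frac1{16},\ |z|<\frac13\}$. From now on $(w,z)\in K$ are the independent variables, and $w=\varrho e^{i\vartheta}$. The unknown is $\Psi=(A,\varphi)$, where $\zeta=w+A(w,z)$ and $\varphi$ changes sign when $\vartheta$ increases by $2\pi$. We set
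\[
U=\cD\Psi:=(\nabla A,\ \varphi,\ \varrho\nabla\varphi),\qquad d\mu=\varrho^{2\alpha-2}\,dw\,dz .
\]
Then $|U|\le C\delta$ and $a(z)=A(0,z)$. In particular $a$ has Lipschitz constant at most $C\delta$. In what follows $h$ is a small real number, and $\Delta_hf(w,z)=f(w,z+h)-f(w,z)$.

\begin{lemma}\label{holder}
We have $|\Delta_hU|\le C|h|^\gamma$ on compact subsets of $K$.
\end{lemma}

\pf The model $u^Z$ is homogeneous and invariant along its axis. So the corresponding quantity $U^Z$ is a smooth function of $\vartheta$ alone. By (\ref{whitney}),
\begin{equation}\label{UZ}
|U(w,z)-U^{Z(z)}(\vartheta)|\le C\varrho^\gamma ,
\end{equation}
and $U-U^{Z(z)}$ has bounded $C^\gamma$ seminorm on the ball of radius $c\varrho$ about $(w,z)$. This proves the lemma when $|h|\le c\varrho$. If $|h|>c\varrho$, we use (\ref{UZ}) at both heights to replace $w$ by $c^{-1}|h|e^{i\vartheta}$, with an error $C|h|^\gamma$, and then apply the first case. $\Box$

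\begin{lemma}\label{EL}
Call $\Phi=(B,\chi)$ admissible if it has compact support in $K$, $B$ is Lipschitz, $\chi$ is antiperiodic in $\vartheta$, and $\cD\Phi$ is bounded. For all admissible $\Phi$,
\begin{equation}\label{weak}
\int\big[2\mathcal Q(U,\cD\Phi)+\mathcal N(w,U)\cdot\cD\Phi\big]\,d\mu=0 .
\end{equation}
Here $\mathcal Q$ is the symmetric bilinear form with
\[
\mathcal Q(\cD\Phi,\cD\Phi)=4|B_{\bar w}|^2+|B_z|^2+4\varrho^2|\nabla\chi|^2-\chi^2 .
\]
The function $\mathcal N$ is smooth in $U$ near $0$, its $U$-derivatives are bounded uniformly in $w$, and $|\mathcal N_U|\le C(|U|+\Lambda)$. Moreover
\begin{equation}\label{coercive}
\int\mathcal Q(\cD\Phi,\cD\Phi)\,d\mu\ge c\int|\cD\Phi|^2\,d\mu .
\end{equation}
\end{lemma}

\pf The Jacobian of the change of variables is $J=|1+A_w|^2-|A_{\bar w}|^2$, and
\[
\big(|\partial_{x_1}w|^2+|\partial_{x_2}w|^2\big)J=2+4|A_{\bar w}|^2/J .
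\]
The other terms in (\ref{metric}) vanish to second order in $U$. Transforming them, we find that the energy is
\[
\alpha^2\int\big[2+\mathcal Q(U,U)+\mathcal R(\vartheta,U)+\alpha^{-2}\varrho^{2-2\alpha}G(\varrho^\alpha)J\big]\,d\mu ,
\]
where $\mathcal R$ is smooth and $O(|U|^3)$. The coefficient of $J$ is $O(\Lambda)$. For small $\epsilon$ the pair $\Psi+\epsilon\Phi$ defines a bi-Lipschitz change of variables, and hence a competitor for $u$. Differentiating in $\epsilon$ gives (\ref{weak}), with $\mathcal N$ the $U$-gradient of the last two terms.

Since $0<\alpha<1$, the function $|w|^{2\alpha-2}$ is a Muckenhoupt $A_2$ weight in the plane. The Beurling transform, which takes $B_{\bar w}$ to $B_w$, is therefore bounded on the weighted $L^2$ space \cite{CF}. This controls $\nabla B$. For antiperiodic $\chi$ we have the Wirtinger and Hardy inequalities
\[
\int(4\chi_\vartheta^2-\chi^2)\,d\vartheta\ge0,\qquad\int\chi_\varrho^2\,\varrho^{2\alpha+1}\,d\varrho\ge\alpha^2\int\chi^2\varrho^{2\alpha-1}\,d\varrho .
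\]
Together they control first $\chi$ and then $\chi_\vartheta$. This proves (\ref{coercive}). $\Box$

\medskip
For $\ell>0$ we write $f\in\cB^\ell$ if $f\in L^2_{loc}(K,\mu)$ and, for some integer $M>\ell$, we have $\|\Delta_h^Mf\|_{L^2(K',\mu)}=O(|h|^\ell)$ on every compact $K'\subset K$. This is the local Besov space $B^\ell_{2,\infty}$ in $z$, with values in the weighted $L^2$ space in $w$. We use three standard facts about it; see \cite{T}.

First, the definition is independent of $M>\ell$. Second, if $f$ is locally in $L^2(\mu)$ and $f_z\in\cB^\ell$, then $f\in\cB^{\ell+1}$. Third, suppose that $f\in\cB^\ell$ is bounded, that $|\Delta_hf|\le C|h|^\gamma$, and that $0<\lambda<1$. Then
\begin{equation}\label{interp}
\|\Delta_h^mf\|_{L^{2/\lambda}(K',\mu)}=O\big(|h|^{\lambda\ell+(1-\lambda)\gamma}\big)\qquad\text{if }m>\lambda\ell+(1-\lambda)\gamma .
\end{equation}
The last fact follows by cutting off in $z$ and applying H\"older's inequality to each Littlewood--Paley piece.

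\begin{lemma}\label{boot}
For every $\ell>0$ we have $U\in\cB^\ell$.
\end{lemma}

\pf By Lemma~\ref{holder}, $U\in\cB^\gamma$. We assume $U\in\cB^\ell$ and prove $U\in\cB^{\ell+\gamma}$. Fix an integer $M$ with $M>\ell+1$ and $\ell/M<1-\gamma$.

For fixed $(w,z)$ let $p$ be the polynomial of degree at most $M$ with $p(j)=U(w,z+jh)$ for $j=0,\dots,M$. By Newton's formula, $p^{(M)}=\Delta_h^MU$, and on $[0,M]$
\[
|p^{(m)}|\le C_M\sum_{m\le m'\le M}|\Delta_h^{m'}U|\quad(m\ge1),\qquad|p-U(w,z)|\le C_M|h|^\gamma .
\]
We also have
\[
\Delta_h^M\mathcal N(w,U)=\int_{[0,1]^M}\big(\mathcal N(w,p(\cdot))\big)^{(M)}(\tau_1+\dots+\tau_M)\,d\tau .
\]
For small $h$ the chain rule therefore gives
\begin{equation}\label{chain}
|\Delta_h^M\mathcal N(w,U)|\le C\delta_0|\Delta_h^MU|+E_h ,
\end{equation}
with $C$ independent of $M$. Here $E_h$ is a finite sum of constant multiples of products $\prod_{i=1}^I|\Delta_h^{m_i}U|$, with $I\ge2$, $1\le m_i\le M$ and $\sum m_i\ge M$.

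We apply (\ref{interp}) to the factors, with $\lambda_i=m_i/\sum_jm_j$. This is allowed, because $\lambda_i\ell+(1-\lambda_i)\gamma\le m_i\ell/M+\gamma<m_i$. The exponents of $|h|$ add up to $\ell+(I-1)\gamma$. By H\"older's inequality,
\[
\|E_h\|_{L^2(K',\mu)}=O(|h|^{\ell+\gamma}).
\]
Next, $A_z$ and $\varrho\varphi_z$ are components of $U$. So $A$ and $\varrho\varphi$ lie in $\cB^{\ell+1}$, and $S_h=|\Delta_h^MA|+\varrho|\Delta_h^M\varphi|$ satisfies $\|S_h\|_{L^2(K',\mu)}=O(|h|^{\ell+1})$.

Let $\eta$ be a cut-off function in $K$, and take $\Phi=\Delta_{-h}^M(\eta^2\Delta_h^M\Psi)$ in (\ref{weak}). Neither $\mu$ nor $\mathcal N$ depends explicitly on $z$, so the differences can be transferred to $U$ and $\mathcal N(w,U)$. Commuting $\cD$ with $\eta$ produces terms bounded by $C_\eta S_h$. Let $X$ be the norm of $\cD(\eta\Delta_h^M\Psi)$ in $L^2(\mu)$. Then (\ref{coercive}) and (\ref{chain}) give
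\[
cX^2\le C\delta_0X^2+C_\eta\big(X+\|S_h\|\big)\big(\|S_h\|+\|E_h\|\big),
\]
where the norms are taken on the support of $\eta$. For small $\delta_0$, depending only on $k$, we conclude that $X=O(|h|^{\ell+\gamma})$. $\Box$

\medskip\noindent{\bf Proof of Theorem~\ref{local}.} It remains to prove the two assertions of smoothness. Since $\varrho^{1-2\alpha}$ is integrable at $0$, integration along rays shows that every Lipschitz function $B$ satisfies
\[
|B(0)|^2\le C\int_{|w|<1/32}\big(|B|^2+|\nabla B|^2\big)\varrho^{2\alpha-2}\,dw .
\]
We apply this to $\Delta_h^MA(\cdot,z)$ and use Lemma~\ref{boot}. It gives $\|\Delta_h^Ma\|_{L^2_{loc}}=O(|h|^\ell)$ for all $M>\ell+1$ and all $\ell$. Hence $a\in C^\infty$.

Averaging (\ref{UZ}) over $\tau<\varrho<2\tau$ gives, locally in $z$,
\[
\|\Delta_h^MU^{Z(\cdot)}\|_{L^2(d\vartheta\,dz)}\le C_{M,\ell}\big(\tau^\gamma+\tau^{-\alpha}|h|^\ell\big).
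\]
Taking $\tau=|h|^{\ell/(\alpha+\gamma)}$, with $\ell$ arbitrary, shows that $z\mapsto U^{Z(z)}$ is smooth with values in $L^2(d\vartheta)$. The models near $u_0$ with axis through a given point have six real parameters, those of $v_0$ above. The map from these parameters to $U^Z$ is smooth. Its differential at $u_0$ is injective, since $c_1$ is recovered from $A_z$, $c_2$ from $A_w$, and $c_3,c_4$ from $\varphi$. So $u^Z$ depends smoothly on $Z$. $\Box$

\section{The defect set and orientability}

Let $Q\not\equiv0$ be a local minimizer of (\ref{energy}) in a domain $\Omega\subset\R^3$. We denote by $\Gamma$ the set of points of $\cZ$ at which some tangent map is a model, and put $V=\cZ\setminus\Gamma$.

\begin{theorem}\label{global}
Let $k>1$.

$($i$)$ The set $\Gamma$ is relatively open in $\cZ$ and is an embedded one-dimensional $C^\infty$ submanifold of $\Omega$. At each point of $\Gamma$ the tangent map is unique, and it depends smoothly on the point. The line field is non-orientable on small loops around $\Gamma$.

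$($ii$)$ The set $V$ has no accumulation point in $\Omega$.

$($iii$)$ If $y\in V$ and $R$ is small, then $\cZ\cap B_R(y)\setminus\{y\}$ consists of an even number, possibly zero, of disjoint smooth arcs. Each arc runs from $y$ to $\partial B_R(y)$ and meets every sphere about $y$ transversally.

For $\frac13\le k\le1$ the same statements hold in the open set $\Omega\setminus\{y\in\cZ:N_y\ge2\alpha\}$.
\end{theorem}

\pf At a point of $\Gamma$ a suitable rescaling of $u$ satisfies (\ref{delta}). So (i) follows from Theorem~\ref{local} and (\ref{whitney}).

Now let $y\in\cZ$, with $N_y<2\alpha$ if $k\le1$. Given any sequence $R_j\to0$, we pass to a subsequence along which $u_j=H(R_j)^{-1/2}u(y+R_j\,\cdot)$ converges to a tangent map $u_*$. Suppose that $|\omega|=1$ and $u_*(\omega)=0$. By (\ref{reduce}) and Proposition~\ref{straight}, any tangent map of $u_*$ at $\omega$ is a model with axis in the direction $\omega$. So in some fixed small ball about $\omega$, after rescaling and normalizing, $u_j$ satisfies (\ref{delta}) for all large $j$, with $\delta$ as small as we wish.

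By Theorem~\ref{local}, the zeros of $u_j$ near $\omega$ form a single smooth curve, almost parallel to $\omega$, at each point of which the tangent map is a model. Finitely many such neighbourhoods cover the zeros of $u_*$ on the unit sphere. Elsewhere on the sphere $u_j\ne0$ for large $j$, by uniform convergence.

The sequence $R_j$ was arbitrary. It follows that, for all sufficiently small $R$, the set $\cZ\cap\partial B_R(y)$ is finite, is contained in $\Gamma$, and consists of transversal intersections. In particular $y$ is not an accumulation point of $V$. Since $\cZ$ is closed, this proves (ii).

By transversality the number of intersections is independent of $R$, and they trace out disjoint arcs tending to $y$. On the sphere with these points removed the line field is continuous. Each small loop around one of the points represents the nontrivial element of $\pi_1(\R P^2)=\mathbb Z_2$, and the sum of these classes is zero. So the number of arcs is even. $\Box$

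\begin{corollary}
Let $k>1$ and let $\Omega$ be simply connected. The line field of $Q$ has a continuous orientation on $\Omega\setminus\cZ$ if and only if the smooth curve $\Gamma$ is empty.
\end{corollary}

\pf If $\Gamma$ is non-empty, Theorem~\ref{global}(i) provides a non-orientable loop. Otherwise $\cZ$ is locally finite, so $\Omega\setminus\cZ$ is simply connected and the continuous line field lifts to $\mathbb S^2$. $\Box$

\begin{remark}\rm
Defect lines do occur. Minimize (\ref{energy}) in a cylinder about the $z$-axis with boundary values $u_0$. Almost every horizontal section contains circles, close to the boundary, on which the minimizer is uniformly close to $u_0$. Each such section contains a zero. So $\cZ$ is uncountable, and for $k>1$ the curve $\Gamma$ is non-empty.
\end{remark}

\begin{remark}\rm
Theorem~\ref{global} does not decide whether arcs actually meet at points of $V$, nor whether they have limiting tangents there. For $k\le1$ it says nothing about zeros of frequency at least $2\alpha$, since Proposition~\ref{straight} then does not exclude lines of higher strength.
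\end{remark}

\end{document}
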